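\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,framed,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Thr}{\textsf{Threshold}}

\title{Improved Bounds on the Communication Complexity\\ of Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A linear program in $d$ variables with $L$-bit coefficients has its constraints divided among $s$ servers, and a coordinator must solve it exactly. Vempala, Wang and Woodruff showed that the randomized communication complexity of this task lies between $\tOm(sd+d^2L)$ and $\tO(sd^3L)$. We improve both bounds.

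We first prove that $\Omega(sd^2L)$ bits are needed just to test feasibility, for all large $d$ and $L\ge4\log d$. This holds for any number of rounds, and exceeds by a factor of $d$ the lower bound of Ghadiri et al.\ for protocols with few rounds. The hard instances have at most $2d$ constraints per server. On such inputs, sending everything to the coordinator is therefore optimal up to a constant factor.

We then give a protocol that solves every linear program exactly with $\tO(sd^{2.5}L+d^3L)$ bits, with no assumption on conditioning or on random perturbations. In the blackboard model it uses $\tO(sd+d^3L)$ bits. For $s\ge d$, the gap between the known bounds in the coordinator model falls from at least $d^2$ to $\sqrt d$, up to logarithmic factors.
\end{abstract}

\section{Introduction}

When the constraints of an optimization problem are stored on many machines, a basic measure of cost is the number of bits the machines exchange. Vempala, Wang and Woodruff \cite{VWW} studied this cost in two models. In the \emph{coordinator model}, each of $s$ servers has a private channel to a coordinator. In the \emph{blackboard model}, everything that is written is seen by everyone. The input consists of $n$ constraints in $d$ variables with $L$-bit integer coefficients, divided arbitrarily among the servers. As in \cite{VWW}, a tilde hides factors polylogarithmic in $sndL$.

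For linear systems their bounds are tight. In the coordinator model the deterministic complexity is $\widetilde\Theta(sd^2L)$ and the randomized complexity is $\widetilde\Theta(sd+d^2L)$. For linear programs they proved an upper bound of $\tO(sd^3L)$ and a randomized lower bound of $\tOm(sd+d^2L)$ \cite[Theorem 1.9]{VWW}, and they posed the true complexity as an open problem.

The lower bound is inherited from linear systems. There, randomization allows the $d^2L$ bits that describe a solution to be paid for once, instead of once per server.

\begin{question}\label{q:lower}
Does randomization give the same saving for linear programs, or must a typical server exchange $d^2L$ bits?
\end{question}

Two quite different protocols in \cite{VWW} arrive at $d^3L$ bits per server. Clarkson's algorithm \cite{Cla} sends every server $\tO(d)$ vertices of $\tO(d^2L)$ bits each. The center of gravity method sends every server $\tO(d^2L)$ cutting planes of $\tO(d)$ bits each. A smaller cost per server is obtained in \cite{VWW} only for randomly perturbed inputs.

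\begin{question}\label{q:upper}
Can every linear program be solved exactly with substantially fewer than $d^3L$ bits per server?
\end{question}

\paragraph{Related Work.}
The closest later work is by Ghadiri, Lee, Padmanabhan, Swartworth, Woodruff and Ye \cite{GLP}. They prove an $\Omega(sdL)$ lower bound for feasibility when $\log d\le5L$, for protocols with at most $cL/\log L$ rounds per server, where $c$ is a constant \cite[Theorem 1.16]{GLP}. They also give an interior point protocol that uses $\tO(sd^{1.5}L+d^2L)$ bits to reach inverse polynomial accuracy on well-conditioned inputs. At accuracy $\varepsilon$ their bound contains the term $sd^{1.5}\log^2(1/\varepsilon)$. Exact solution can require $\log(1/\varepsilon)=\Omega(dL)$, so this does not improve the worst case.

In constant dimension, \cite{VWW} prove an $\tOm(sL)$ lower bound using $2^{\Omega(L)}$ constraints, and Assadi, Karpov and Zhang \cite{AKZ} give tradeoffs between rounds and communication. Braverman, Kol, Moran and Saxena \cite{BKMS} consider two parties whose constraints come from a public set of size $N$. Their $O(d^2\log d\log N)$ upper bound for feasibility is $\tO(d^3L)$ for the set of all $L$-bit constraints. Their $\Omega(d\log(N/d))$ lower bound is for a specially constructed set, as is the recent encoding of a finite field inner product into a linear program in \cite{HPB}.

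\subsection{Our Contributions}

We answer both questions. Table \ref{tab:results} compares the results with earlier work.

\begin{table}[htb]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{llll}
\hline\hline
Model & Task & Previous bound & This paper\\
\hline
Coordinator & Solving & $\tO(sd^3L)$ \cite{VWW} & $\tO(sd^{2.5}L+d^3L)$\\
Coordinator & Solving & $\tOm(sd+sL+d^2L)$ \cite{VWW} & $\Omega(sd^2L)$\\
Coordinator & Feasibility & $\Omega(sdL)$, few rounds \cite{GLP} & $\Omega(sd^2L)$\\
Blackboard & Solving & $\tO(\min\{sd+d^4L,\,sd^3L\})$ \cite{VWW} & $\tO(sd+d^3L)$\\
Blackboard & Feasibility & $\Omega(s+L)$ \cite{VWW} & $\Omega(s+d^2L)$\\
\hline
\end{tabular}
\caption{Randomized communication for exact linear programming. The new lower bounds are stated for large $d$ and $L\ge4\log d$.}
\label{tab:results}
\end{table}

\subsubsection{Lower Bound}

\begin{theorem}\label{thm:lower}
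Let $s\ge2$, let $d$ be sufficiently large, and let $L\ge4\log d$. Testing feasibility of a linear program requires $\Omega(sd^2L)$ bits of randomized communication in the coordinator model, even if each server holds at most $2d$ constraints. So does finding an optimal solution of a program that is promised to have one.
\end{theorem}

With at most $2d$ constraints per server, the entire input has $O(sd^2L)$ bits. For these programs the complexity is thus $\Theta(sd^2L)$, with no logarithmic loss, and randomization does not help. The theorem also shows that linear programs are harder than linear systems by a factor of $\tOm(\min\{s,dL\})$. For $1\le L<4\log d$ we obtain a lower bound of $\Omega(sd^2/\log d)$.

\subsubsection{Upper Bound}

\begin{theorem}\label{thm:upper}
Every linear program can be solved exactly, with probability at least $0.99$, using $\tO(sd^{2.5}L+d^3L)$ bits in the coordinator model and $\tO(sd+d^3L)$ bits in the blackboard model.
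\end{theorem}

In the coordinator model this saves a factor of $\min\{s,\sqrt d\}$, up to logarithms. By the reductions in \cite[Section 8]{VWW}, the same bounds hold for exact $\ell_\infty$ regression, and for $(1+\varepsilon)$-approximate $\ell_p$ regression with constant $p>2$ and constant $\varepsilon$.

We do not determine the complexity for arbitrary $n$. The two theorems differ by a factor of $\tO(\sqrt d)$ when $s\ge\sqrt d$, and by $\tO(d/s)$ for smaller $s$.

\subsection{Our Techniques}

\subsubsection{Lower Bound}

One server fixes a point by linear equations, and every other server has to check its inequalities at that point. Checking one inequality means comparing an inner product with a threshold. This is also the source of hardness in \cite{GLP}, and it can account for only $O(dL)$ bits. To gain a factor of $d$, we put $\Omega(d)$ independent vectors into a single point at different scales:
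\[
x=v_1+\eta v_2+\eta^2v_3+\cdots,\qquad \eta=2^{-\Theta(L)}.
\]
This point can be defined with $O(d)$ variables and $L$-bit coefficients. A server's $i$-th inequality has a normal $u_i$, and further coefficients that cancel $\ip{u_i}{v_j}$ for $j<i$. Whether it holds depends only on $\ip{u_i}{v_i}$.

The cancelling coefficients correlate the inputs. However, they reveal only a small fraction of the entropy of each $v_j$. They also form a triangular pattern, which fits the conditioning in the direct sum argument for information cost \cite{BBCR,BR}. Symmetrization \cite{PVZ} then supplies the factor $s$.

For a single comparison we need an $\Omega(dL)$ information lower bound, for any number of rounds, on a distribution where the answer is always yes. We get it from a Fourier analytic inequality for rectangles. Fourier analysis was applied to low-dimensional halfspace problems in \cite{HHL}, and rectangle inequalities with an auxiliary distribution were used in \cite{CR}. The passage from rectangles to information is in the spirit of \cite{BW,KLLRX}.

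\subsubsection{Upper Bound}

Clarkson's algorithm announces the optimal vertex of a sample of the constraints, and doubles the weight of every constraint that this vertex violates. The vertex itself is not essential. Any point that satisfies the sample and has a better value than the true optimum will do. We therefore choose the point from a full-dimensional polytope, and pick one with a short description.

If the servers know a parallelepiped that contains this polytope and has at most $2^U$ times its volume, then some point of the polytope can be named with about $U$ bits. A parallelepiped that fits closely can be named with $\tO(d^2L)$ bits, using constraints as its sides. We send a new one only when the volume ratio exceeds $2^U$. The logarithm of the volume has range $\tO(d^2L)$, so $\tO(d)$ points cost
\[
\tO\Big(d\cdot U+\frac{d^2L}{U}\cdot d^2L\Big)
\]
bits per server. We take $U\approx d^{1.5}L$.

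This accounting needs the successive polytopes to be almost nested, which we arrange in two ways. First, we never discard a sampled constraint, and we sample only the newly created weight. This also reduces the number of constraints sent from $\tO(d^3)$ to $\tO(d^2)$. Second, since the optimum is unknown, we adjust a target value as in level methods \cite{LNN}. Our rule for doing so keeps the total expansion of the polytopes small.

\section{Preliminaries}

\subsection{Notation}

Logarithms are in base two, $[n]=\{1,\dots,n\}$, and $\chi(\alpha)=\exp(2\pi\mathrm{i}\alpha)$. We write $H(\cdot)$, $I(\cdot\,;\cdot)$ and $\KL(\cdot\|\cdot)$ for entropy, mutual information and relative entropy. For a sequence $v_1,v_2,\dots$, the terms before and after the $i$-th are denoted $v_{<i}$ and $v_{>i}$. A power of two may have a negative exponent.

\subsection{Models of Computation and Problem Settings}

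The servers $P_1,\dots,P_s$ hold a partition of $n$ constraints $\ip{a_i}{x}\le b_i$ on $x\in\R^d$. An equation counts as two constraints. The coordinator knows an objective vector $c$. All coefficients are integers in $[-2^L,2^L]$, where $L\ge1$. To \emph{test feasibility} is to decide whether the constraints have a common solution. To \emph{solve} the program is to output a feasible point minimizing $\ip cx$, or to report correctly that the program is infeasible or unbounded.

Messages are self-delimiting. In the coordinator model, a server's behavior depends only on its input, the coins it sees, and the messages on its own channel. Local computation is free. The cost of a protocol is the worst-case total number of bits sent, and a randomized protocol must succeed with probability $0.99$ on every input. Our lower bound allows public coins, while our protocol uses only private coins. We assume that $n$ is known to all, which costs $O(s\log n)$ bits.

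\subsection{Standard Tools}

\begin{lemma}[Large sieve \cite{MV}]\label{lem:sieve}
If the real numbers $\xi_r$ are pairwise at distance at least $\delta$ modulo one, then for all complex $z_0,\dots,z_{q-1}$,
\[
\sum_r\Big|\sum_{v=0}^{q-1}z_v\chi(v\xi_r)\Big|^2\le(q+1/\delta)\sum_{v=0}^{q-1}|z_v|^2 .
\]
\end{lemma}

\begin{lemma}[Minkowski--Radon, see \cite{BF}]\label{lem:centroid}
If $K\subseteq\R^k$ is a convex body with centroid $o$ and $y\in K$, then $o+(o-y)/k\in K$.
\end{lemma}

The next lemma is the data processing inequality applied to the indicator of an event.

\begin{lemma}\label{lem:kl}
For probability measures $\mathbb P,\mathbb Q$ and an event $\mathcal B$, we have $\mathbb P(\mathcal B)\log(1/\mathbb Q(\mathcal B))\le\KL(\mathbb P\|\mathbb Q)+1$.
\end{lemma}

\section{A Lower Bound for Linear Programming}\label{sec:lower}

This section proves Theorem \ref{thm:lower}. Throughout it, $d$ is sufficiently large, $L\ge4\log d$, and
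\[
m=\lfloor d/2\rfloor,\qquad \ell=\lfloor m/1000\rfloor,\qquad q=2^{\lfloor L/3\rfloor}.
\]
Then $q\ge2m$ and $q^3\le2^L$. Let $\cU=\{0,\dots,q-1\}^m$, and let $J$ be the set of the $q^3$ integers in $(-q^3/4,\,3q^3/4]$. Note that $0\le\ip uv<q^3/2$ for all $u,v\in\cU$.

\subsection{The Hard Instance}

The variables are $x\in\R^m$ and $y\in\R^\ell$, and the remaining variables are unused. Server $P_s$ has a tuple $V=(v_1,\dots,v_\ell)\in\cU^\ell$ and holds the equations
\begin{equation}\label{eq:point}
y_1=1,\qquad y_j=q^3y_{j+1}\quad(1\le j<\ell),\qquad x=\sum_{j=1}^\ell y_jv_j .
\end{equation}
Every other server holds $\ell$ inequalities. Its $i$-th inequality is given by a \emph{row} $Y_i=(u_i,\theta_i,(w_{ij})_{j<i})$, with $u_i\in\cU$ and $\theta_i,w_{ij}\in J$, and reads
\begin{equation}\label{eq:row}
\ip{u_i}{x}-\sum_{j<i}w_{ij}y_j\ \ge\ \theta_iy_i .
\end{equation}
All coefficients lie in $[-2^L,2^L]$, and each server has at most $2d$ constraints. We call the row $Y_i$ \emph{consistent} if $w_{ij}=\ip{u_i}{v_j}$ for all $j<i$.

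\begin{lemma}\label{lem:instance}
The unique solution of \eqref{eq:point} satisfies a consistent row $Y_i$ if and only if $\ip{u_i}{v_i}\ge\theta_i$.
\end{lemma}
\begin{proof}
Substitute \eqref{eq:point} into \eqref{eq:row} and divide by $y_i>0$. The terms with $j<i$ cancel, leaving
\[
\ip{u_i}{v_i}-\theta_i+\sum_{j>i}q^{-3(j-i)}\ip{u_i}{v_j}\ge0 .
\]
The sum is nonnegative and at most $(q^3/2)/(q^3-1)<1$, and $\ip{u_i}{v_i}-\theta_i$ is an integer.
\end{proof}

\subsection{Information Lower Bound for the \Thr\ Problem}

In the \Thr\ problem, Alice has $v\in\cU$ and Bob has $(u,\theta)\in\cU\times J$. They must accept if and only if $\ip uv\ge\theta$.

Let $\nu$ be the uniform distribution on inputs. Let $Z$ be the sum of eight independent uniform elements of $\{0,\dots,q-1\}$, so that $0\le Z<8q$. For $0\le j\le8$, define the distribution $\mu_j$ by choosing $u,v,Z$ independently, with $u$ and $v$ uniform, and setting
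\[
\theta=\ip uv-Z+8qj .
\]
This value is always in $J$. The correct answer is always to accept under $\mu_0$, and always to reject under $\mu_j$ for $j\ge1$.

\begin{lemma}\label{lem:rect}
Let $C_0=(16\pi)^8$. For all $f:\cU\to[0,1]$ and $g:\cU\times J\to[0,1]$, the product $fg=f(v)g(u,\theta)$ satisfies
\[
\E_{\mu_0}[fg]\le\sum_{j\text{ odd}}\binom8j\E_{\mu_j}[fg]+\frac{C_0}{q}\,\E_\nu[fg]+2^8q^{3-m/8}.
\]
\end{lemma}

We prove Lemma \ref{lem:rect} in Section \ref{sec:rect}. Here we use it to bound the information in a transcript.

\begin{lemma}\label{lem:info}
Consider a private-coin protocol for \Thr\ with error at most $10^{-3}$ on every input. Let $S$ be its transcript, including the output. When the input is drawn from $\mu_0$,
\[
I(S;v,u,\theta)\ge\frac m{128}\log q .
\]
\end{lemma}
\begin{proof}
Let $p_\tau$ be the probability of the transcript $\tau$ on an input drawn from $\nu$. Transcripts with $p_\tau=0$ never occur, and we ignore them. The probability of $\tau$ on a given input is a function of Alice's input times a function of Bob's input. Since $\nu$ is a product distribution, we can normalize the two factors so that
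\[
\Pr[S=\tau\mid v,u,\theta]=p_\tau f_\tau(v)g_\tau(u,\theta),\qquad f_\tau,g_\tau\ge0,\qquad \E_\nu f_\tau=\E_\nu g_\tau=1 .
\]
Put $K=q^{m/32}$, and let $\mathcal B$ be the event that $f_S(v)>K$ or $g_S(u,\theta)>K$.

Apply Lemma \ref{lem:rect} to $f=f_\tau\mathbf 1[f_\tau\le K]/K$ and $g=g_\tau\mathbf 1[g_\tau\le K]/K$. Multiply by $K^2p_\tau$ and sum over the accepting transcripts $\tau$. This gives
\[
\Pr_{\mu_0}[\text{accept and not }\mathcal B]\le\sum_{j\text{ odd}}\binom8j\Pr_{\mu_j}[\text{accept}]+\frac{C_0}q+2^8q^{3-m/16}.
\]
The sum is at most $128\cdot10^{-3}$, so the right side is at most $1/4$ for large $d$. Under $\mu_0$ the protocol accepts with probability at least $0.999$. Hence $\Pr_{\mu_0}[\mathcal B]\ge1/2$.

Let $\mathbb P$ be the joint law of the input and $S$ under $\mu_0$. Let $\mathbb Q$ give $S$ the same marginal, but draw the input independently from $\nu$. Markov's inequality gives $\mathbb Q(\mathcal B)\le2/K$. The pair $(u,v)$ is uniform under $\mu_0$ and $|J|=q^3$, so
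\[
\KL(\mathbb P\|\mathbb Q)=I(S;v,u,\theta)+\KL(\mu_0\|\nu)\le I(S;v,u,\theta)+3\log q .
\]
By Lemma \ref{lem:kl}, $I(S;v,u,\theta)\ge\frac12\log(K/2)-3\log q-1$. For large $m$ this is at least $\frac m{128}\log q$.
\end{proof}

\subsection{Randomized Lower Bound for Testing Feasibility}

Take a protocol for testing feasibility in the coordinator model. A constant number of repetitions reduces its error to $10^{-3}$. Let $C$ be the resulting cost, and let $R$ denote the public coins.

Choose $V$ uniformly. A \emph{random $i$-th row} is the consistent row with $u_i$ uniform and $\theta_i=\ip{u_i}{v_i}-Z_i$, where $Z_i$ is a fresh copy of $Z$. It can be generated from $v_1,\dots,v_i$ alone, and by Lemma \ref{lem:instance} it is always satisfied. Give each of $P_1,\dots,P_{s-1}$ its own random rows, independently given $V$.

\paragraph{Reduction to two parties.}
One of these servers, say $P_1$, exchanges at most $C/(s-1)$ bits with the coordinator in expectation. Let Bob play $P_1$, with rows $Y=(Y_1,\dots,Y_\ell)$. Let Alice, who holds $V$, play everybody else. She generates the rows of $P_2,\dots,P_{s-1}$ privately, and announces the output at the end. For every $V$ and every consistent $Y$, this two-party protocol decides with error at most $10^{-3}$ whether all rows of $Y$ are satisfied.

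Let $\Pi$ be its transcript on random $V$ and $Y$. A random bit string of expected length $\lambda$ has entropy $O(\lambda+1)$, so
\begin{equation}\label{eq:entropy}
H(\Pi)=O(C/s+1).
\end{equation}

\paragraph{Choosing a scale.}
Let $D_i=(R,v_{<i},Y_{>i})$. The rows $Y_{<i}$ are generated from $v_{<i}$ and fresh randomness, so they are independent of $v_i$ given $(Y_i,D_i)$. The row $Y_i$ is generated from $v_{<i}$, $v_i$ and fresh randomness, so it is independent of $v_{>i}$ given $(v_i,D_i)$. Therefore
\begin{align*}
I(\Pi;v_i\mid Y_i,D_i)&\le I(\Pi,Y_{<i};v_i\mid Y_i,D_i)=I(\Pi;v_i\mid R,Y,v_{<i}),\\
I(\Pi;Y_i\mid v_i,D_i)&\le I(\Pi,v_{>i};Y_i\mid v_i,D_i)=I(\Pi;Y_i\mid R,V,Y_{>i}).
\end{align*}
By the chain rule, the right sides sum over $i$ to $I(\Pi;V\mid R,Y)$ and $I(\Pi;Y\mid R,V)$ respectively. Each of these is at most $H(\Pi)$. We can thus fix an index $i$ with
\begin{equation}\label{eq:scale}
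I(\Pi;v_i\mid Y_i,D_i)+I(\Pi;Y_i\mid v_i,D_i)\le2H(\Pi)/\ell .
\end{equation}

\paragraph{Embedding \Thr.}
Given an input $(v,u,\theta)$ of \Thr, Alice sets $v_i=v$. She samples $R$, the other vectors $v_j$, and random rows $Y_{>i}$, and sends $D_i$ to Bob. Bob now knows $v_{<i}$. He forms the consistent row $Y_i$ with $(u_i,\theta_i)=(u,\theta)$, and samples random rows $Y_{<i}$. They then run the two-party protocol above.

All rows other than $Y_i$ are satisfied. By Lemma \ref{lem:instance}, this is a private-coin protocol for \Thr\ with error at most $10^{-3}$. Its transcript is $S=(D_i,\Pi)$. When the input is drawn from $\mu_0$, the variables $R,V,Y,\Pi$ have the joint distribution used in \eqref{eq:scale}. Given $D_i$, the row $Y_i$ and the pair $(u,\theta)$ determine each other. Hence
\begin{align*}
I(S;v,u,\theta)&=I(D_i;v,u,\theta)+I(\Pi;v_i\mid D_i)+I(\Pi;Y_i\mid v_i,D_i)\\
&\le I(D_i;v,u,\theta)+I(Y_i;v_i\mid D_i)+2H(\Pi)/\ell .
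\end{align*}
The last step uses $I(\Pi;v_i\mid D_i)\le I(Y_i;v_i\mid D_i)+I(\Pi;v_i\mid Y_i,D_i)$ and \eqref{eq:scale}.

If we delete from $D_i$ the numbers $w_{ri}=\ip{u_r}{v_i}$ for $r>i$, what remains is independent of $(v,u,\theta)$. So $I(D_i;v,u,\theta)\le3\ell\log q$. Also, $u$ is independent of $(v,D_i)$, so $I(Y_i;v_i\mid D_i)=I(\theta;v\mid u,D_i)\le3\log q$. Lemma \ref{lem:info} now gives, for large $m$,
\[
\frac{2H(\Pi)}\ell\ge\Big(\frac m{128}-3\ell-3\Big)\log q\ge\frac m{256}\log q .
\]
Thus $H(\Pi)=\Omega(d^2L)$, and \eqref{eq:entropy} yields $C=\Omega(sd^2L)$.

\paragraph{Variants.}
For optimization, replace $y_1=1$ in \eqref{eq:point} by $0\le y_1\le1$, and minimize $-y_1$. All other constraints are homogeneous, so the program is feasible and bounded. An optimal solution has $y_1=1$ if the original instance is feasible, and $y_1=0$ otherwise.

In the blackboard model, we take $\Pi$ to be the whole blackboard and obtain $C=\Omega(d^2L)$. A lower bound of $\Omega(s)$ is given in \cite[Theorem 9.2]{VWW}.

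Finally, suppose $1\le L<4\log d$. Use the hard instance with bit length $L'=\lceil4\log d\rceil$ and dimension $d'=\lfloor d/(L'+1)\rfloor$. For each variable $z^{(0)}$, introduce variables $z^{(1)},\dots,z^{(L')}$, and give $P_s$ the equations $z^{(j)}=2z^{(j-1)}$. Expanding the coefficients in binary produces an equivalent program in at most $d$ variables, with coefficients in $\{0,\pm1,\pm2\}$. The lower bound becomes $\Omega(s(d')^2L')=\Omega(sd^2/\log d)$.

We record the outcome, which includes Theorem \ref{thm:lower}.

\begin{theorem}
Let $s\ge2$, let $d$ be sufficiently large, and let $L\ge4\log d$. Testing feasibility of a linear program, or solving one that has an optimal solution, requires $\Omega(sd^2L)$ bits in the coordinator model and $\Omega(s+d^2L)$ bits in the blackboard model. The first bound holds with at most $2d$ constraints per server. For every $L\ge1$, both tasks require $\Omega(sd^2/\log d)$ bits in the coordinator model.
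\end{theorem}

\section{A Protocol for Linear Programming}\label{sec:upper}

This section proves Theorem \ref{thm:upper}. We work in dimension $k=d+1$.

\subsection{Describing a Point in a Polytope}

A \emph{box} is a set of the form
\[
Q=\{y\in\R^k:\ |\ip{\alpha_i}{y}-\beta_i|\le w_i\text{ for all }i\in[k]\},
\]
where the $\alpha_i$ are linearly independent and the \emph{widths} $w_i$ are powers of two. We write $\lambda Q$ for the box obtained by multiplying all widths by $\lambda$.

The first lemma is a form of the quantitative Helly theorem \cite{BKP}. Its proof is the usual maximum determinant argument for barycentric spanners \cite{AK}.

\begin{lemma}\label{lem:box}
Let $K=\{y\in\R^k:\ip{\alpha_j}{y}\le\beta_j\text{ for all }j\}$ be a bounded polytope with nonempty interior. There is a box $Q\supseteq K$, defined by $k$ of the pairs $(\alpha_j,\beta_j)$, with $\vol(Q)\le(2k)^{2k}\vol(K)$. The width belonging to $(\alpha_j,\beta_j)$ is at most $4k\max_{y\in K}(\beta_j-\ip{\alpha_j}y)$.
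\end{lemma}
\begin{proof}
Discard the inequalities with $\alpha_j=0$. Let $o$ be the centroid of $K$, and put $\sigma_j=\beta_j-\ip{\alpha_j}o>0$. By Lemma \ref{lem:centroid}, every $y\in K$ satisfies
\[
0\le\beta_j-\ip{\alpha_j}y\le(k+1)\sigma_j .
\]
Choose $k$ of the vectors $\alpha_j/\sigma_j$ whose determinant has the largest absolute value, and number them $1,\dots,k$. They are independent because $K$ is bounded. Let $w_i$ be the power of two in $[(k+1)\sigma_i,2(k+1)\sigma_i)$. The resulting box $Q$ contains $K$, and $w_i\le4k\sigma_i$.

By Cramer's rule, every $\alpha_j/\sigma_j$ is a combination of the chosen vectors with coefficients in $[-1,1]$. So $K$ contains the set $\{y:|\ip{\alpha_i}{y-o}|\le\sigma_i/k\text{ for all }i\in[k]\}$. The volume of $Q$ is $\prod_i(kw_i/\sigma_i)\le(2k)^{2k}$ times the volume of this set.
\end{proof}

\begin{lemma}\label{lem:point}
Let $K$ be a convex body inside a box $Q$, with $\vol(K)\ge2^{-U}\vol(Q)$. Then some point of $K$ can be specified with $O(U+k\log k)$ bits to a party who knows only $Q$.
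\end{lemma}
\begin{proof}
After an affine change of coordinates determined by $Q$, we may assume $Q=[0,1]^k$. We fix the coordinates one at a time. Suppose $j$ coordinates are still free, and the current slice of $K$ has $j$-dimensional volume $V_j>0$. We use the convention that a point has $0$-dimensional volume $1$.

Let $\lambda_j\le1$ be the length of the range of the last free coordinate on this slice. Some value of that coordinate gives a section of volume at least $V_j/\lambda_j$. The slice contains a point whose coordinate differs from that value by at least $\lambda_j/2$. Shrink the section toward this point by factors between $1-1/k$ and $1$. By convexity, all values in an interval of length $\lambda_j/(2k)$ give sections of volume at least
\[
(1-1/k)^{k-1}V_j/\lambda_j\ge V_j/(e\lambda_j).
\]
The interval contains a dyadic number with $\lceil\log(2k/\lambda_j)\rceil$ bits after the binary point. We fix the coordinate to this number, so that $V_{j-1}\ge V_j/(e\lambda_j)$.

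At the end, $1=V_0\ge2^{-U}e^{-k}/\prod_j\lambda_j$. Hence $\sum_j\log(1/\lambda_j)\le U+k\log e$, and the $k$ dyadic numbers have a self-delimiting encoding of the stated length.
\end{proof}

\subsection{Preprocessing}

We first pass to a bounded, full-dimensional program with a unique optimum. This step is routine and needs no communication. Let $\Delta=k!\,2^{kL}$, write $y=(x,z)\in\R^d\times\R$, and let $B=[-\Delta,\Delta]^d\times[0,\Delta]$. From now on, the $i$-th constraint means $\ip{a_i}x-z\le b_i$. For $G\subseteq[n]$, put
\[
\cP(G)=\{(x,z)\in B:\ \ip{a_i}x-z\le b_i\text{ for all }i\in G\}.
\]
Since $k2^L\le\Delta-1$, each $\cP(G)$ contains the unit cube $[0,1]^d\times[\Delta-1,\Delta]$.

By Cramer's rule, the coordinates of a vertex of $\cP(G)$ have a common denominator that is at most $\Delta$. Take any two vertices, possibly for different sets $G$. The values of an integer linear function at them are then either equal or at least $\Delta^{-2}$ apart. We call this the \emph{gap property}.

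Let $N=1000(n+2k)^k$, $W=2kN2^L\Delta$ and $M=3W\Delta^2$. The coordinator draws $r\in[N]^k$ uniformly and uses the objective
\[
f(y)=M^2z+M\ip cx+\ip ry .
\]
On $B$, each of $\ip cx$ and $\ip ry$ varies by at most $W$, and $f$ varies by at most $M^3$. Note that $\log M=\tO(dL)$.

\begin{lemma}\label{lem:prep}
With probability at least $0.999$, $f$ has a unique minimizer on every $\cP(G)$. In that case, let $(x^*,z^*)$ be the minimizer on $\cP([n])$. The original program is feasible if and only if $z^*=0$, and if it has an optimal solution then $x^*$ is one.
\end{lemma}
\begin{proof}
The direction of an edge of $\cP(G)$ is determined by $k-1$ of the $n+2k$ inequalities. For each such direction, $f$ is constant along it with probability at most $1/N$. A union bound proves uniqueness.

We have $M^2\Delta^{-2}>MW+W$ and $M\Delta^{-2}>W$. By the gap property, $(x^*,z^*)$ therefore minimizes $z$ on $\cP([n])$, and subject to this it minimizes $\ip cx$. Every nonempty face of the original feasible region contains a point of $[-\Delta,\Delta]^d$. Indeed, it contains a minimal face, which is the solution set of some of the equations $\ip{a_i}x=b_i$, and Cramer's rule bounds a basic solution of these. Applying this to the whole region and to the optimal face proves the remaining claims.
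\end{proof}

Let $f^*$ be the minimum of $f$ on $\cP([n])$. The dual program has an optimal solution with at most $k$ nonzero entries. So we can fix a set $G^*$ of at most $k$ constraints such that the minimum of $f$ on $\cP(G^*)$ is also $f^*$.

\subsection{The Protocol}

Let $\delta_0$ be the least power of two that is at least $M^3$. Let $h$ be the least integer with $2^{(h-1)k}>\delta_0\Delta^2$. The other parameters are
\begin{gather*}
D=k(\lfloor\log n\rfloor+1),\qquad T=D+k+1,\qquad U=d^{1.5}L+2k\log(2k),\\
\kappa=k\ln(n+1)+7,\qquad p=\min\{1,\kappa/n\}.
\end{gather*}
Thus $2\le h=\tO(L)$, and $T$ and $\kappa$ are $\tO(d)$. The protocol appears in Figure \ref{alg:main}. In it, $G_t$ is the set of all constraints that the coordinator has received before round $t$, and $f_t$ is the minimum of $f$ on $\cP(G_t)$.

\begin{figure}[!htb]
\begin{framed}
\begin{enumerate}
\item Each server creates one \emph{copy} of each of its constraints. Whenever a copy is created, now or later, the server sends that constraint to the coordinator with probability $p$, using a fresh coin.
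\item For $t=0,1,\dots,T-1$:
\begin{enumerate}[(a)]
\item The coordinator forms $K_t=\{y\in\cP(G_t):f(y)\le f_t+\delta_t\}$.
\item If $t=0$ or $\vol(K_t)<2^{-U}\vol(Q)$, the coordinator replaces $Q$ by the box of Lemma \ref{lem:box} for $K_t$, and sends it to all servers.
\item The coordinator sends all servers a point $y_t\in K_t$, encoded relative to $Q$ as in Lemma \ref{lem:point}.
\item Each server doubles the number of copies of each of its constraints that $y_t$ violates. The new copies are sampled as in Step 1.
\item The coordinator finds the least power of two $\rho_t\ge1$ with $f_{t+1}-f_t\le\rho_t\delta_t$, and sets $\delta_{t+1}=2^{-h}\rho_t\delta_t$. It sends $\log\rho_t$ to all servers, and everyone replaces $Q$ by $4\rho_tQ$.
\end{enumerate}
\item The coordinator outputs the minimizer of $f$ on $\cP(G_T)$.
\end{enumerate}
\end{framed}
\caption{Protocol for linear programming in the coordinator model}
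\label{alg:main}
\end{figure}

\subsubsection{Correctness}

Let $g_t=f^*-f_t$. This sequence is nonnegative and nonincreasing. Call round $t$ \emph{low} if $\delta_t<g_t$. The coordinator does not know which rounds are low. We show that every round that is not low shrinks a potential, and that there are few low rounds.

\begin{lemma}\label{lem:potential}
Let $\Psi_t=\max\{\delta_t,2^{1-h}g_t\}$. Then $\Psi_0=\delta_0$ and $\Psi_{t+1}\le\Psi_t$. If round $t$ is not low, then $\Psi_{t+1}\le2^{1-h}\Psi_t$. Moreover, $2^{-hT}\delta_0\le\delta_t\le\delta_0$ for all $t\le T$.
\end{lemma}
\begin{proof}
The first claim holds because $g_0\le M^3\le\delta_0$. Since $f_{t+1}-f_t\le g_t$, the minimality of $\rho_t$ gives $\rho_t\delta_t\le\max\{\delta_t,2g_t\}$. Together with $g_{t+1}\le g_t$, this implies
\[
\Psi_{t+1}\le2^{1-h}\max\{\delta_t,g_t\}.
\]
The right side is always at most $\Psi_t$, and it equals $2^{1-h}\Psi_t$ when $\delta_t\ge g_t$. Finally, $\delta_t\le\Psi_t\le\delta_0$ and $\delta_{t+1}\ge2^{-h}\delta_t$.
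\end{proof}

The next lemma shows that Steps 2(b) and 2(c) can always be carried out.

\begin{lemma}\label{lem:contain}
Each $K_t$ contains an axis-parallel cube of side $2^{-hT}$. At Step 2(c) of round $t$, we have $K_t\subseteq Q$ and $\vol(K_t)\ge2^{-U}\vol(Q)$.
\end{lemma}
\begin{proof}
Let $v$ minimize $f$ on $\cP(G_t)$. Since $f$ varies by at most $\delta_0$ on $B$, the set $K_t$ contains $v+(\delta_t/\delta_0)(\cP(G_t)-v)$. The first claim follows from Lemma \ref{lem:potential}, because $\cP(G_t)$ contains a unit cube.

We prove $K_t\subseteq Q$ by induction. It holds after each replacement in Step 2(b). Suppose $K_t\subseteq Q$, and let $y\in K_{t+1}$. Then $y\in\cP(G_t)$ and
\[
f(y)\le f_{t+1}+\delta_{t+1}\le f_t+2\rho_t\delta_t .
\]
So the point $y'=v+(y-v)/(2\rho_t)$ lies in $K_t$, as does $v$. Since $y=2\rho_ty'-(2\rho_t-1)v$ with $y',v\in Q$, the triangle inequality gives $y\in4\rho_tQ$.

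The volume bound follows from the test in Step 2(b) and from $U\ge2k\log(2k)$.
\end{proof}

The copies that get created depend on the earlier samples. As in adversarially robust sampling \cite{BY}, we handle this by a union bound over a family of sets that is fixed in advance.

\begin{lemma}\label{lem:sample}
With probability at least $0.999$, for every $t$, the point $y_t$ violates fewer than $n$ of the copies that exist at the start of round $t$.
\end{lemma}
\begin{proof}
If $p=1$, then $G_0=[n]$ and nothing is violated. Assume $p=\kappa/n$. Call $X\subseteq[n]$ a \emph{pattern} if it is the set of constraints violated by some point of $\R^k$. Increasing $z$ slightly does not change this set, so every pattern occurs on an open cell of the arrangement of the $n$ constraint hyperplanes. There are thus at most $\sum_{j\le k}\binom nj\le(n+1)^k$ patterns.

Fix a pattern $X$, and list the copies of its constraints in order of creation. Each one is sent with probability $p$, whatever has happened before. The probability that this list reaches length $n$ with none of its first $n$ members sent is at most $(1-p)^n\le e^{-\kappa}$. With probability at least $1-e^{-7}>0.999$, this happens for no pattern. Now take $X$ to be the pattern of $y_t$. Since $y_t\in\cP(G_t)$, no copy of a constraint in $X$ was sent before round $t$. So there are fewer than $n$ such copies.
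\end{proof}

Assume the events of Lemmas \ref{lem:prep} and \ref{lem:sample}. A constraint that is violated for the $j$-th time has $2^{j-1}$ copies at that moment, so $j\le\lfloor\log n\rfloor+1$. In a low round we have $y_t\in B$ and $f(y_t)\le f_t+\delta_t<f^*$, so $y_t$ violates a constraint of $G^*$. There are therefore at most $D$ low rounds, and at least $k+1$ rounds are not low. By Lemma \ref{lem:potential} and the choice of $h$,
\[
g_T\le2^{h-1}\Psi_T\le2^{-(h-1)k}\delta_0<\Delta^{-2}.
\]
The gap property gives $f_T=f^*$. The point $(x^*,z^*)$ lies in $\cP(G_T)$ and attains this value. By uniqueness, it is the output.

By Lemma \ref{lem:prep}, the coordinator now knows whether the original program is feasible, and has an optimal solution if one exists. A feasible program is unbounded exactly when
\[
\min\{\ip cx:\ \ip{a_i}x\le0\text{ for all }i,\ x\in[-1,1]^d\}<0 .
\]
A second run of the protocol decides this, with the $2d$ additional constraints given to $P_1$.

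\subsubsection{Communication Complexity}

\paragraph{Points.}
By Lemma \ref{lem:point}, Step 2(c) costs $O(TU)=\tO(d^{2.5}L)$ bits per server in total.

\paragraph{Boxes.}
We first bound the cost of one box. Each of its $k$ inequalities is an input constraint, a side of $B$, or the inequality $f(y)\le f_t+\delta_t$. The first two kinds take $\tO(dL)$ bits each. The last occurs at most once, and consists of $k+1$ rational numbers with $O(\log M+hT)=\tO(dL)$ bits each.

Each width is at most $2^{\tO(dL)}$ by Lemma \ref{lem:box}. It is at least $2^{-hT-1}$, because the box contains a cube of side $2^{-hT}$ and its normals are nonzero integer vectors. The widths can thus be sent through their exponents, with $\tO(1)$ bits each. In all, one box costs $\tO(d^2L)$ bits per server.

To count the boxes, we follow the quantity $\Phi=\log\vol(Q)$. For the first box, $\Phi\le k\log(2\Delta)+2k\log(2k)$. By Lemma \ref{lem:contain}, we always have $\Phi\ge-khT$. Step 2(e) increases $\Phi$ by $k\log(4\rho_t)$, and Lemma \ref{lem:potential} gives
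\[
\prod_{t<T}\rho_t=2^{hT}\delta_T/\delta_0\le2^{hT}.
\]
So all increases together are at most $kT(h+2)$. Each replacement after the first decreases $\Phi$ by more than $U-2k\log(2k)=d^{1.5}L$. The number of boxes sent is therefore at most
\[
1+\frac{k\log(2\Delta)+2k\log(2k)+kT(2h+2)}{d^{1.5}L}=\tO(\sqrt d).
\]
They cost $\tO(d^{2.5}L)$ bits per server. The numbers $\log\rho_t$ cost a further $\tO(d)$.

\paragraph{Constraints.}
On the event of Lemma \ref{lem:sample}, each round creates fewer than $n$ copies, so at most $(T+1)n$ copies are ever created. Among the first $(T+1)n$ copies, the expected number sent is at most $(T+1)\kappa$. By Markov's inequality, with probability at least $0.999$ at most $1000(T+1)\kappa=\tO(d^2)$ of them are sent. They cost $\tO(d^3L)$ bits. Marking the ends of the servers' replies costs $O(sT)$ bits.

\medskip
We abort a run that exceeds these bounds. Each of the two runs then fails with probability at most $0.003$.

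In the blackboard model, $c$ and $r$ are posted at the start, using $\tO(d^2+dL)$ bits. Every server sees $G_t$ and can carry out the coordinator's steps itself, with ties broken by a fixed rule. Only the sampled constraints and the $O(sT)$ end markers have to be written after that.

This establishes Theorem \ref{thm:upper} in the following form.

\begin{theorem}
Two runs of the protocol in Figure \ref{alg:main} solve any linear program exactly, with probability at least $0.99$, in $\tO(d)$ rounds. They use $\tO(sd^{2.5}L+d^3L)$ bits in the coordinator model and $\tO(sd+d^3L)$ bits in the blackboard model.
\end{theorem}

\section{The Rectangle Inequality}\label{sec:rect}

It remains to prove Lemma \ref{lem:rect}. We return to the notation of Section \ref{sec:lower}. Let
\[
\mathcal F=\{\alpha\in\R:\ q^{-3/2}\le|\alpha|\le q^{-1/2}\}.
\]
We show that no rectangle correlates with the inner product at frequencies in $\mathcal F$. The distributions $\mu_j$ were chosen so that their alternating sum has very little weight at the other frequencies.

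\begin{lemma}\label{lem:band}
For $\alpha\in\mathcal F$ and any $f,g:\cU\to[0,1]$, independent uniform $u,v\in\cU$ satisfy
\[
\big|\E\,f(v)g(u)\chi(\alpha\ip uv)\big|\le q^{-m/8}.
\]
\end{lemma}
\begin{proof}
Let $F$ be the $q\times q$ matrix with entries $\chi(\alpha ab)$ for $0\le a,b<q$. Divide its rows into at most $2q|\alpha|+1$ blocks, each with at most $\lfloor1/|\alpha|\rfloor$ consecutive rows. Within a block, the numbers $\alpha a$ are pairwise at distance at least $|\alpha|$ modulo one. Applying Lemma \ref{lem:sieve} to each block bounds the operator norm:
\[
\|F\|^2\le(2q|\alpha|+1)(q+1/|\alpha|)=2q^2|\alpha|+3q+1/|\alpha|\le6q^{3/2}.
\]
The expectation equals $q^{-2m}g^TF^{\otimes m}f$, and both vectors have Euclidean norm at most $q^{m/2}$. Its absolute value is thus at most $(\|F\|/q)^m\le(6q^{-1/2})^{m/2}$. This is at most $q^{-m/8}$ once $q\ge6^4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rect}]
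For an integer $t$, let $\phi(t)=\Pr[Z=t]$ and $\psi(t)=\sum_{j=0}^8(-1)^j\binom8j\phi(t+8qj)$. Under $\mu_j$, the probability of $\theta$ given $u,v$ is $\phi(\ip uv-\theta+8qj)$. Hence
\[
A:=\sum_{j=0}^8(-1)^j\binom8j\E_{\mu_j}[fg]=\sum_{\theta\in J}\E_{u,v}\big[f(v)g(u,\theta)\,\psi(\ip uv-\theta)\big].
\]
Let $\widehat\psi(\alpha)=\sum_t\psi(t)\chi(-\alpha t)$, and define $\widehat\phi$ in the same way. By Fourier inversion,
\[
A=\sum_{\theta\in J}\int_{-1/2}^{1/2}\widehat\psi(\alpha)\chi(-\alpha\theta)\,\Gamma_\theta(\alpha)\,d\alpha,
\qquad \Gamma_\theta(\alpha)=\E_{u,v}\big[f(v)g(u,\theta)\chi(\alpha\ip uv)\big].
\]

We have $\widehat\psi(\alpha)=\widehat\phi(\alpha)(1-\chi(8q\alpha))^8$. For $|\alpha|\le1/2$, summing a geometric series gives $|\widehat\phi(\alpha)|\le\min\{1,(2q|\alpha|)^{-8}\}$. Also $|1-\chi(8q\alpha)|\le\min\{2,16\pi q|\alpha|\}$. Therefore
\[
|\widehat\psi(\alpha)|\le\min\big\{2^8,\ (16\pi q|\alpha|)^8,\ (q|\alpha|)^{-8}\big\}.
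\]

On $\mathcal F$ we use the first of these bounds and Lemma \ref{lem:band}. Since $|J|=q^3$, this range contributes at most $2^8q^{3-m/8}$ to $|A|$. Outside $\mathcal F$, the other two bounds give $|\widehat\psi(\alpha)|\le C_0q^{-4}$. Since $f$ and $g$ are nonnegative, $\sum_\theta|\Gamma_\theta(\alpha)|\le q^3\E_\nu[fg]$. Altogether,
\[
|A|\le\frac{C_0}q\,\E_\nu[fg]+2^8q^{3-m/8}.
\]
The lemma follows by moving the terms of $A$ with odd $j$ to the right side, and dropping the nonnegative terms with even $j\ge2$.
\end{proof}

\section{Discussion}

For large $d$ and $L\ge4\log d$, the randomized complexity of linear programming with $2d$ constraints per server is $\Theta(sd^2L)$. With polynomially many constraints and $s\ge\sqrt d$, the exponent of $d$ lies between $2$ and $2.5$, and we leave its value open. A better lower bound will need instances in which no server knows the solution, since a known vertex can be checked with $\tO(sd^2L)$ bits. Our protocol gives no improvement for a constant number of servers, where the bounds remain $\Omega(d^2L)$ and $\tO(d^3L)$. Its cost also contains factors of $\log n$, which the center of gravity protocol of \cite{VWW} avoids. Removing them would extend the improvement to programs with exponentially many constraints.

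\end{document}
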